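\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[Interior regularity of complex Monge-Amp\`ere equations]{Interior regularity of complex Monge-Amp\`ere equations on Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a complex version of Pogorelov's interior regularity theorem for H\"older continuous solutions, and determine the optimal modulus of continuity. It follows that the Dirichlet problem with zero boundary value has a solution which is smooth in the interior on every bounded Lipschitz pseudoconvex domain, and that solutions of the Calabi-Yau equation in big classes are smooth on the ample locus. On hyperconvex domains interior regularity can fail.
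\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J,\omega)$ be a connected Hermitian manifold of complex dimension $n\geq 2$, and let $\chi$ be a smooth real $(1,1)$-form, not necessarily closed. Write $\fg[u]=\chi+\sqrt{-1}\partial\overline{\partial}u$. Given a smooth function $\psi>0$, we study the equation
\begin{equation}\label{mainequ}
\fg[u]^n=\psi\,\omega^n,\qquad \fg[u]\geq 0 \quad\mbox{in } M,
\end{equation}
and, when $M$ has a boundary, its Dirichlet problem
\begin{equation}\label{bdy}
u=\varphi \quad\mbox{on } \partial M.
\end{equation}
A \textit{solution} always means a continuous viscosity solution. For closed $\chi$ this is the same as a continuous solution in the sense of Bedford-Taylor \cite{BT}; see \cite{EGZ,Wang}. The \textit{singular set} $\Sigma$ of $u$ is the complement of the largest open subset of the interior on which $u$ is smooth. A $C^2$ function $w$ is \textit{admissible} if $\fg[w]>0$. A quasi-plurisubharmonic function $w$ is \textit{strictly $\chi$-PSH} if locally $\fg[w]\geq\epsilon\omega$ for some $\epsilon>0$.

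Caffarelli-Kohn-Nirenberg-Spruck \cite{CKNS} solved the Dirichlet problem on strictly pseudoconvex domains. Guan \cite{Guan} and Guan-Li \cite{GuanLi} replaced the condition on the boundary by the existence of a subsolution,
\begin{equation}\label{subsolution}
\underline{u}\in C^\infty(\bar M),\quad \fg[\underline u]>0,\quad \fg[\underline u]^n\geq\psi\,\omega^n \mbox{ in }\bar M,\quad \underline u=\varphi\mbox{ on }\partial M.
\end{equation}
Under the analogous hypothesis Collins-Picard \cite{CP} treated Hessian equations, and Yuan \cite{Yuan} treated a large class of fully nonlinear equations on Hermitian manifolds with arbitrary smooth boundary.

Hypothesis \eqref{subsolution} excludes a basic problem. If $\chi=0$ and $\varphi=0$, it forces $\partial M$ to be strictly pseudoconvex. In real variables no subsolution is needed for this problem: by Pogorelov's interior estimate, the solution with zero boundary value is smooth inside every bounded convex domain \cite{Pog,CY}. In complex variables B{\l}ocki proved that a continuous solution exists on every bounded hyperconvex domain \cite{Bl96}, and that it is smooth if the domain is convex \cite{Bl00}. To our knowledge, interior smoothness has remained open even for general smooth weakly pseudoconvex domains.

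A main obstruction is the interior gradient estimate. The blow-up argument used in \cite{Yuan} and the recent direct estimates \cite{ChuLiu,GuoSong} are global. The local regularity theorems of B{\l}ocki-Dinew \cite{BD} and Li-Li-Zhang \cite{LLZ} start from $u\in W^{2,p}$ with $p>n(n-1)$, or from $u\in C^{1,\beta}$ with $\beta$ close to $1$. See also \cite{JLZ} for recent work on interior regularity. Our main result starts from an arbitrary H\"older exponent.

\begin{theorem}\label{thm-main}
Let $u$ be a locally H\"older continuous solution of \eqref{mainequ}, and let $w$ be strictly $\chi$-PSH on an open subset $D$ of the interior of $M$. Then the restriction of $w-u$ to $\Sigma\cap D$ has no finite local maximum. In particular, if $\{u<w\}$ is relatively compact in $D$, then $u$ is smooth near each of its points.
\end{theorem}

This is a complex counterpart of the theorems of Pogorelov and Caffarelli \cite{Caf}, by which the singularities of a real Monge-Amp\`ere equation run to the boundary along sets where the solution is affine. A first consequence is that, for interior regularity, the differential inequality $\fg[\underline u]^n\geq\psi\,\omega^n$ in \eqref{subsolution} can be dropped.

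\begin{theorem}\label{thm-manifold}
Let $\bar M$ be compact with smooth boundary, let $0<\psi\in C^\infty(\bar M)$, and let $\varphi\in C^\infty(\bar M)$ be admissible. Then every solution $u\in C(\bar M)$ of \eqref{mainequ}-\eqref{bdy} which is locally H\"older continuous in the interior is smooth there.
\end{theorem}

On pseudoconvex domains no assumption on the solution is needed.

\begin{theorem}\label{thm-domain}
Let $\Omega\subset\mathbb{C}^n$ be a bounded pseudoconvex domain with Lipschitz boundary, and let $\psi$ be smooth and positive near $\bar\Omega$. Then the problem
\begin{equation}\label{dirichlet}
\det(u_{i\bar j})=\psi \mbox{ in }\Omega,\qquad u=0\mbox{ on }\partial\Omega
\end{equation}
has a unique plurisubharmonic solution $u\in C^\infty(\Omega)\cap C(\bar\Omega)$. If $\partial\Omega$ is smooth, the same holds for every boundary value $\varphi$ which is smooth and strictly plurisubharmonic on $\bar\Omega$.
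\end{theorem}

Next we turn to the Calabi-Yau theorem \cite{Yau}. Let $(M,\omega)$ be a closed K\"ahler manifold, let $\chi$ be closed with big cohomology class, and suppose $\int_M\psi\,\omega^n=\mathrm{vol}([\chi])$. Boucksom-Eyssidieux-Guedj-Zeriahi \cite{BEGZ} solved \eqref{mainequ}, in the sense of non-pluripolar products, by a potential with minimal singularities. They proved that it is smooth on the ample locus when $[\chi]$ is also nef, and left the general case open. H\"older continuity on the ample locus was proved in \cite{DDGHKZ}. We remove the nef assumption.

\begin{theorem}\label{thm-big}
For every big class $[\chi]$, this potential is smooth on the ample locus of $[\chi]$.
\end{theorem}

Finally we determine how much continuity is needed. Let $\Lambda$ be a nondecreasing function on $[1,\infty)$ with $t\leq\Lambda(t)\leq t^2$. We call $u$ \textit{$\Lambda$-continuous} if for each compact subset of a coordinate chart there is $C\geq1$ such that, for all $t\geq1$,
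\begin{equation}\label{modulus}
|u(z)-u(z')|\leq Ce^{-t}\quad\mbox{whenever } |z-z'|\leq e^{-C\Lambda(t)}.
\end{equation}
Local H\"older continuity is the case $\Lambda(t)=t$.

\begin{theorem}\label{thm-sharp}
Theorem \ref{thm-main} holds for $\Lambda$-continuous solutions if
\begin{equation}\label{osgood}
\int_1^\infty\frac{dt}{\Lambda(t)}=\infty.
\end{equation}
If \eqref{osgood} fails, then for every $n\geq2$ there is a bounded hyperconvex domain $\Omega\subset\mathbb{C}^n$ on which the solution of \eqref{dirichlet} with $\psi=1$ is $\Lambda$-continuous but not in $C^2(\Omega)$.
\end{theorem}

The paper is organized as follows. Section \ref{sec2} states the three propositions on which the proof rests. They are proved in Sections \ref{sec3}--\ref{sec5}. Theorems \ref{thm-manifold}--\ref{thm-big} are deduced in Section \ref{sec6}, and the examples are constructed in Section \ref{sec7}. Two known estimates are recorded in Appendix \ref{appendix}.

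\section{Sketch of proof}\label{sec2}

Theorem \ref{thm-main} is local. Until the end of Section \ref{sec5}, $u$ is a $\Lambda$-continuous solution near a closed coordinate ball $\bar B\subset\mathbb{C}^n$. We identify $(1,1)$-forms with Hermitian matrices, write $X(\xi)=X_{i\bar j}\xi^i\bar\xi^j$, and absorb the volume form into $\psi$. The equation becomes $\det\fg[u]=\psi$. Norms, traces and $\Delta$ are Euclidean. Constants $C$ may depend on $n$, $B$, $\chi$, $\psi$, $w$, $\sup|u|$ and the constant in \eqref{modulus}.

Put $\det_+X=\det X$ if $X\geq0$, and $\det_+X=0$ otherwise. That $u$ is a solution means that $\det_+\fg[q]\geq\psi$ where a $C^2$ function $q$ touches $u$ from above, and $\det_+\fg[q]\leq\psi$ where $q$ touches $u$ from below.

The first condition gives $\tr(Y\fg[u])\geq n(\psi\det Y)^{1/n}$ for every constant matrix $Y>0$. This inequality is linear with constant coefficients, so it also holds in the sense of distributions. Letting $Y$ run over a countable dense set, we see that $\fg[u]$ is a nonnegative matrix of measures, and that
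\begin{equation}\label{ac}
\mbox{its absolutely continuous part has determinant }\geq\psi\mbox{ a.e.}
\end{equation}

Fix a smooth radial mollifier $\eta$, nonincreasing in $|y|$ and positive exactly on the open unit ball. Set
\[u_\rho(z)=\int u(z+\rho y)\eta(y)\,dy,\qquad U(z,\rho)=u_\rho(z)+K\rho^2,\]
where $K$ depends on $\chi$ and is chosen in Section \ref{sec3}. The function $\tilde\eta(y)=\int_{|y|}^\infty s\eta(s)\,ds$ satisfies $0\leq\tilde\eta\leq\eta$ and $\nabla\tilde\eta=-y\eta$. Hence
\begin{equation}\label{jensen}
\rho\,\partial_\rho u_\rho(z)=\rho^2\int\Delta u(z+\rho y)\,\tilde\eta(y)\,dy.
\end{equation}
Here and below such integrals denote pairings with measures. For $0<p\leq c\ll1$ define
\begin{equation}\label{transform}
\begin{aligned}
v_p(z)&=\min_{0<\rho\leq\sqrt c}\Big\{U(z,\rho)+p\log\frac{\sqrt c}{\rho}\Big\},\\
\bar v&=\frac{1}{c-c^2}\int_{c^2}^cv_p\,dp,\qquad E=\frac{\bar v-u}{c}.
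\end{aligned}
\end{equation}
The function $E$ is our substitute, at scale $\sqrt c$, for the quantity $\log\Delta u$ in Yau's second order estimate. It obeys a similar maximum principle.

\begin{proposition}\label{prop-max}
Let $w$ be smooth and admissible near $\bar B$. There are positive constants $c_0$, $A_0$, $C$ with the following property. If $c\leq c_0$, $A_0\leq A\leq c^{-1/4}$, and $E-A(u-w)$ has a local maximum at $z\in B$, then $E(z)\leq C$.
\end{proposition}

The second proposition converts a bound at a single scale into smoothness.

\begin{proposition}\label{prop-scale}
Let $N=100n$. There is $Q_0$ such that if $Q\geq Q_0$, $\rho=Q^{-N}$, $z_0\in\bar B$ and
\[U(\cdot,\rho)-u\leq Q\rho^2\quad\mbox{on }B(z_0,1/Q),\]
then $u$ is smooth and $\tr\fg[u]\leq Q^N$ on $B(z_0,Q^{-N})$.
\end{proposition}

Together they carry a bound $e^m$ for $\fg[u]$ on $\{u-w\leq s\}$ to a bound $e^{Cm}$ on a larger sublevel set. The gain in $s$ is of order $m/\Lambda(Cm)$. For a H\"older continuous solution it does not tend to zero, and under \eqref{osgood} the successive gains have infinite sum. This leads to

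\begin{proposition}\label{prop-local}
Assume \eqref{osgood}, and let $w$ be smooth and admissible near $\bar B$. If $u>w$ on $\Sigma\cap\partial B$, then $u>w$ on $\Sigma\cap\bar B$.
\end{proposition}

The function $v_p$ is the Legendre transform of Kiselman \cite{Kis} and Demailly \cite{Dem}. It was used to prove regularity in \cite{BeD,DDGHKZ,DT}, through the fact that it preserves positivity. We need in addition that it almost preserves the inequality $\det\fg\geq\psi$, and improves it when the minimizing radius varies quickly. Proposition \ref{prop-scale} is close in spirit to \cite{LLZ}, and combines estimates of Bedford-Taylor, Calabi and Savin.

\section{Proof of Proposition \ref{prop-max}}\label{sec3}

\subsection{Preliminaries}
Regard $U$ as the smooth function
\[(z,\zeta)\mapsto\int u(z+\zeta y)\eta(y)\,dy+K|\zeta|^2,\qquad \zeta\in\mathbb{C}\setminus\{0\},\]
which depends only on $z$ and $|\zeta|$. Since $\int y\,\eta\,dy=0$, there is $C_1$ such that for $\xi\in\mathbb{C}^n$ and $s\in\mathbb{C}$
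\[\int\chi(z+\rho y)(\xi+sy)\,\eta\,dy\leq\chi(z)(\xi)+C_1(\rho^2|\xi|^2+|s|^2).\]
Take $K=C_1+1$. The complex Hessian of $U$ at $(z,\rho)$ then satisfies
\begin{equation}\label{hessU}
\chi(z)(\xi)+\partial\overline\partial U(\xi,s)+C_1\rho^2|\xi|^2\geq\int\fg[u](z+\rho y)(\xi+sy)\,\eta\,dy+|s|^2.
\end{equation}
For $\xi=0$ this gives $(\rho\partial_\rho)^2U\geq4\rho^2$. As $\rho\to0$ we have $U\to u$, and hence $\rho\partial_\rho U\to0$. Thus $U$ is strictly convex in $\log\rho$, $\rho\partial_\rho U\geq2\rho^2$, and $U\geq u$.

It follows that the minimum in \eqref{transform} is attained at the unique radius $\rho_p=\rho_p(z)\leq\sqrt{p/2}$ at which $\rho\partial_\rho U=p$. This radius increases with $p$. Both $\rho_p$ and $v_p$ are smooth in $(z,p)$, and
\begin{equation}\label{dp}
\partial_pv_p=\log(\sqrt c/\rho_p)>0.
\end{equation}
Since $U\geq u$, we have $\frac pc(v_c-u)\leq v_p-u\leq v_c-u$. Therefore
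\begin{equation}\label{compare}
\frac{v_c-u}{2c}\leq E\leq\frac{v_c-u}{c}.
\end{equation}
Finally, testing \eqref{transform} with $\rho=e^{-C\Lambda(\log(1/c))}$ and using \eqref{modulus}, we get
\begin{equation}\label{rough}
v_p-u\leq Cc+Cp\,\Lambda(\log(1/c)),\qquad E\leq C\Lambda(\log(1/c)).
\end{equation}

\subsection{A key ingredient and its proof}
With $t=\log\rho$, implicit differentiation gives $(v_p)_{i\bar j}=U_{i\bar j}-U_{it}U_{t\bar j}/U_{tt}$. Equivalently,
\[\partial\overline\partial v_p(\xi)=\min_{s\in\mathbb{C}}\partial\overline\partial U(\xi,s)=\partial\overline\partial U(\xi,\tau_p(\xi)),\]
where $\tau_p$ is a complex linear form depending on $z$. Put $V_p=\fg[v_p]+C_1cI$.

\begin{lemma}\label{lem-key}
There is $\kappa=\kappa(n)>0$ such that, for small $c$ and at every point of $\bar B$,
\begin{enumerate}
\item $V_p>0$ and $(\det V_p)^{1/n}\geq(1-Cc)\psi^{1/n}$;
\item if $|\tau_p|\geq\frac12$, then $(\det V_p)^{1/n}\geq(1+\kappa)\psi^{1/n}$;
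\item if $|\tau_p|\leq\frac12$, then $p\leq C\rho_p^2(1+\tr V_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho=\rho_p$ and $\tau=\tau_p$. By \eqref{hessU},
\begin{equation}\label{Vp}
V_p(\xi)\geq\int\fg[u](z+\rho y)(\xi+\tau(\xi)y)\,\eta\,dy.
\end{equation}
The linear map $\xi\mapsto\xi+\tau(\xi)y$ has determinant $1+\tau(y)$. So \eqref{ac} and the concavity of $\det^{1/n}$ give
\begin{equation}\label{detVp}
(\det V_p)^{1/n}\geq\int\psi^{1/n}(z+\rho y)\,|1+\tau(y)|^{2/n}\,\eta\,dy.
\end{equation}
We have $\int\log\psi(z+\rho y)\,\eta\,dy\geq\log\psi(z)-C\rho^2$, and $\int\log|1+\tau(y)|\,\eta\,dy\geq0$ by subharmonicity. Jensen's inequality now yields (1).

The integral $\int|1+\tau(y)|^{2/n}\eta\,dy$ depends only on $|\tau|$. The function $|1+\zeta|^{2/n}$ is subharmonic on $\mathbb{C}$, strictly so near $0$. Averaging over circles, we find that the integral is nondecreasing in $|\tau|$ and exceeds $1$ for $\tau\neq0$. Let $1+2\kappa$ be its value at $|\tau|=\frac12$. Since $\psi(z+\rho y)\geq(1-C\sqrt c)\psi(z)$, (2) follows from \eqref{detVp}.

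If $|\tau|\leq\frac12$ and $|y|\leq1$, the singular values of the above linear map are at least $\frac12$. So \eqref{Vp} gives $\int\tr\fg[u](z+\rho y)\,\eta\,dy\leq4\tr V_p$. On the other hand, \eqref{jensen} and $\tilde\eta\leq\eta$ give
\[p=\rho\partial_\rho U\leq C\rho^2\Big(1+\int\tr\fg[u](z+\rho y)\,\eta\,dy\Big).\]
This proves (3).
\end{proof}

\subsection{Completion of the proof}
Let $\fg[w]\geq2\epsilon I$ on $\bar B$, and take $A_0=1+C_1/\epsilon$. Let $\bar V=\fg[\bar v]+C_1cI$, which is the average of $V_p$ over $[c^2,c]$. Up to a constant, the smooth function $q=(\bar v+cAw)/(1+cA)$ touches $u$ from below at $z$. Moreover $(1+cA)\fg[q]\geq\bar V+\epsilon cAI$. Hence at $z$
\begin{equation}\label{touch}
\det\bar V\cdot\big(1+\epsilon cA\tr\bar V^{-1}\big)\leq\det(\bar V+\epsilon cAI)\leq(1+cA)^n\psi.
\end{equation}
Let $b$ be the proportion of $p\in[c^2,c]$ for which $|\tau_p|\geq\frac12$ at $z$. By Lemma \ref{lem-key} and concavity,
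\[(\det\bar V)^{1/n}\geq(1-Cc+\kappa b)\psi^{1/n}.\]
Comparing with \eqref{touch}, we get $b\leq CcA$ and $\tr\bar V^{-1}\leq C$. Since $\det\bar V\leq C$, also $\tr\bar V\leq C$. Thus
\begin{equation}\label{average}
\big|\{p\in[c^2,c]:|\tau_p|\geq\tfrac12\}\big|\leq Cc^{7/4},\qquad\int_{c^2}^c\tr V_p\,dp\leq Cc.
\end{equation}

Let $c^{3/2}\leq p\leq c$. For small $c$, \eqref{average} provides $p'\in[p/2,p]$ with $|\tau_{p'}|<\frac12$ and $\tr V_{p'}\leq Cc/p$. By Lemma \ref{lem-key}(3),
\[\rho_p^2\geq\rho_{p'}^2\geq\frac{p^2}{Cc}.\]
Consequently \eqref{dp} gives, at $z$,
\[v_c-v_{c^{3/2}}\leq\int_0^c\log\frac{Cc}{p}\,dp\leq Cc.\]
Also $v_{c^{3/2}}-u\leq Cc$, by \eqref{rough} and $\Lambda(t)\leq t^2$. Now \eqref{compare} gives $E(z)\leq C$. \qed

\section{Proof of Proposition \ref{prop-scale}}\label{sec4}

We may assume $z_0=0$. Throughout, $Q$ is large.

\subsection{Approximation by a smooth solution}
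Integrate \eqref{jensen} in the radius. Since $\Delta u\geq-C$ and $\tilde\eta$ has a positive lower bound on $\{|y|\leq\frac12\}$, the hypothesis implies
\[\int_{B(z,\rho/4)}|\Delta u|\leq CQ\rho^{2n}\quad\mbox{for }|z|<1/Q.\]
So on $B(0,1/Q)$ the function $f=u_{\rho/4}$ satisfies
\[|f-u|\leq CQ\rho^2,\qquad|\Delta f|\leq CQ,\qquad|\nabla\Delta f|\leq CQ/\rho.\]
The usual estimate for the Newtonian potential gives
\[|D^2f|\leq C\big(Q^2+Q\log(1/\rho)\big)\leq Q^3\quad\mbox{on }B(0,1/(2Q)).\]

Let $r=\sqrt\rho=Q^{-50n}$, and let $l$ be the affine part of $f$ at $0$. On the closed unit ball set
\[\tilde u(y)=r^{-2}(u-l)(ry)+\chi(0)(y),\]
and define $\tilde f$ in the same way from $f$. Then $|\tilde f|_{C^2}\leq CQ^3$ and $|\tilde u-\tilde f|\leq CQr^2\leq r$. The function $\tilde u$ solves $\det(\tilde\chi+\tilde u_{i\bar j})=\tilde\psi$, where $\tilde\chi(y)=\chi(ry)-\chi(0)$ and $\tilde\psi(y)=\psi(ry)$. In particular
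\[|\tilde\chi|_{C^3}+|\tilde\psi-\psi(0)|_{C^3}\leq Cr.\]

By \cite{CKNS} there is a smooth plurisubharmonic $h$ with $\det(h_{i\bar j})=\psi(0)$ in the unit ball and $h=\tilde f$ on its boundary. Recall that $\det^{1/n}(X+\delta I)\geq\det^{1/n}X+\delta$ for $X\geq0$ and $\delta\geq0$. So for large $C$ the functions $h\pm Cr(|y|^2-1)$ are a strict subsolution and a strict supersolution of the equation for $\tilde u$. Therefore
\begin{equation}\label{close}
|\tilde u-h|\leq Cr.
\end{equation}

\subsection{Completion of the proof}
By Lemma \ref{lem-BT}, on $B(0,\frac18)$ we have $|D^2h|\leq CQ^3$ and $[D^2h]_{C^{1/2}}\leq CQ^{3n+3}$. Choose a complex linear map $T$ with $\partial\overline\partial h(0)(Tx)=|x|^2$. Then $\|T\|^2\leq Q^{3n}$ and $\|T^{-1}\|^2\leq CQ^3$. Let $P$ be the pluriharmonic part of the second order Taylor polynomial of $h$ at $0$. With $\ell=Q^{-20n}$, put
\[\hat u(x)=\ell^{-2}(\tilde u-P)(\ell Tx),\qquad|x|\leq1.\]
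By \eqref{close} and Taylor's formula,
\[\big|\hat u-|x|^2\big|\leq Cr\ell^{-2}+CQ^{3n+3}\ell^{1/2}\|T\|^{5/2}\leq CQ^{-n}.\]
Furthermore $\det(\hat\chi+\hat u_{i\bar j})=\hat\psi$ with $|\hat\chi|_{C^3}+|\hat\psi-1|_{C^3}\leq CQ^{3n}r$. By Lemma \ref{lem-Savin}, $\hat u$ is smooth with $|D^2\hat u|\leq C$ for $|x|<\frac12$. Scaling back, $u$ is smooth and $\tr\fg[u]\leq CQ^3\leq Q^N$ on the ball of radius $r\ell/(2\|T^{-1}\|)\geq Q^{-N}$. \qed

\section{Proof of Proposition \ref{prop-local} and Theorem \ref{thm-main}}\label{sec5}

\subsection{Proof of Proposition \ref{prop-local}}
Let $\sigma=u-w$. Choose $a>0$ so that the compact set $Z=\partial B\cap\{\sigma\leq a\}$ does not meet $\Sigma$. Call a point $z$ \textit{$m$-regular} if $u$ is smooth and $\tr\fg[u]\leq e^m$ on $B(z,e^{-m})$. For all large $m$, every point within distance $e^{-m}$ of $Z$ is $m$-regular. Put $N'=34N-16$.

\begin{lemma}\label{lem-step}
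There are constants $m_0$ and $C_2$ with the following property. Let $m\geq m_0$, $s\leq0$ and $A=C_2\Lambda(N'm)$. If all points of $\bar B\cap\{\sigma\leq s\}$ are $m$-regular, then all points of $\bar B\cap\{\sigma\leq s+m/A\}$ are $17Nm$-regular.
\end{lemma}

\begin{proof}
Take $c=e^{-N'm}$ in \eqref{transform}. By \eqref{rough} we can fix $C_2\geq2/a$, independent of $m$ and $s$, so that $E\leq Aa$ on $\bar B$. Then $2m/A\leq a$. Since $A\leq Cm^2$, Proposition \ref{prop-max} applies for large $m$.

At an $m$-regular point, test \eqref{transform} with $\rho=\sqrt c\,e^{-m}$. There $U-u\leq Ce^m\rho^2\leq Cc$, and so $E\leq m+C\leq2m$. We claim that
\begin{equation}\label{three}
E-A(\sigma-s)_+\leq2m\quad\mbox{on }\bar B\cap\{\sigma\leq a\}.
\end{equation}
Consider a maximum point of the left-hand side. If $\sigma\leq s$ there, or if it lies in $Z$, it is $m$-regular and the claim follows. If $\sigma=a$ there, the left-hand side is at most $E-Aa\leq0$. In the remaining case it is an interior local maximum of $E-A\sigma$, and Proposition \ref{prop-max} gives $E\leq C\leq2m$. This proves \eqref{three}.

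Now let $z_0\in\bar B$ with $\sigma(z_0)\leq s+m/A$. By \eqref{modulus} and $\Lambda(t)\leq t^2$, the oscillation of $\sigma$ on $B(z_0,e^{-m})$ is at most $Ce^{-\sqrt m/C}\leq m/A$. So $\sigma\leq s+2m/A\leq a$ on this ball. If the ball meets $\partial B$, it meets $Z$, and we are done.

Otherwise \eqref{three} and \eqref{compare} show that on this ball
\[\big(U(\cdot,\rho_c)-u\big)+c\log\frac{\sqrt c}{\rho_c}=v_c-u\leq8mc.\]
Both terms on the left are nonnegative. Hence $\rho_c\geq\rho:=\sqrt c\,e^{-8m}$, and by monotonicity
\[U(\cdot,\rho)-u\leq8mc\leq e^{17m}\rho^2.\]
For $Q=e^{17m}$ our choice of $N'$ gives $\rho=Q^{-N}$. By Proposition \ref{prop-scale}, $z_0$ is $17Nm$-regular.
\end{proof}

Start with $s_0<\min\{0,\min_{\bar B}\sigma\}$, for which the hypothesis of the lemma is empty. Define
\[m_k=(17N)^km_0,\qquad s_{k+1}=s_k+\frac{m_k}{C_2\Lambda(N'm_k)}.\]
Since $\Lambda$ is nondecreasing,
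\[s_{k+1}-s_k\geq\frac{1}{17NN'C_2}\int_{N'm_k}^{N'm_{k+1}}\frac{dt}{\Lambda(t)}.\]
By \eqref{osgood} there is a first $k$ with $s_k>0$. Applying the lemma $k$ times, we conclude that $\bar B\cap\{\sigma\leq0\}$ does not meet $\Sigma$. \qed

\subsection{Proof of Theorem \ref{thm-main}}
We assume only that $u$ is $\Lambda$-continuous and that \eqref{osgood} holds. This also proves the first part of Theorem \ref{thm-sharp}.

Suppose $(w-u)|_\Sigma$ has a finite local maximum at a point, which we take as the origin of a chart. Subtract $\epsilon|z|^2$ and a constant from $w$. We may then assume that $\fg[w]\geq\epsilon I$ near a small closed ball $\bar B$ about $0$, that $w(0)=u(0)$, and that $w<u$ on $\Sigma\cap\partial B$.

For small $\rho$ the smooth function $w'=w_\rho+K\rho^2$ is admissible near $\bar B$. As in Section \ref{sec3}, it decreases to $w$ when $\rho\downarrow0$. By compactness, $w'<u$ on $\Sigma\cap\partial B$ for small $\rho$. But $w'(0)\geq u(0)$, which contradicts Proposition \ref{prop-local}.

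Finally, suppose $\{u<w\}$ is relatively compact in $D$ and meets $\Sigma$. Then the upper semicontinuous function $w-u$ attains its maximum on $\Sigma\cap D$, which is impossible. \qed

\section{Proof of Theorems \ref{thm-manifold}, \ref{thm-domain} and \ref{thm-big}}\label{sec6}

\subsection{Proof of Theorem \ref{thm-manifold}}
Choose a constant $0<\epsilon<\min\psi$ with $\fg[\varphi]^n\geq\epsilon\,\omega^n$. Then $\varphi$ is a subsolution of the problem $\fg[w]^n=\epsilon\,\omega^n$, $w|_{\partial M}=\varphi$. By \cite{GuanLi}, or by \cite[Theorem 1.2]{Yuan}, this problem has an admissible solution $w\in C^\infty(\bar M)$.

Since $\epsilon<\psi$, the function $u-w$ has no interior maximum. So $u<w$ in the interior. The sets $\{u<w-\delta\}$, $\delta>0$, are relatively compact in the interior and exhaust it. Theorem \ref{thm-main} applies to each of them. \qed

\subsection{Proof of Theorem \ref{thm-domain}}
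Let $\varphi$ denote the boundary value in either case, and let $d$ be the distance to $\partial\Omega$. By Harrington \cite{Har} there are $\gamma\in(0,1)$ and a plurisubharmonic function $\lambda$ on $\Omega$ with $C^{-1}d^\gamma\leq-\lambda\leq Cd^\gamma$. In particular $\Omega$ is hyperconvex, so by \cite{Bl96} there is a unique solution $u\in C(\bar\Omega)$. We check by standard barriers that it is H\"older continuous.

Fix a ball $B(0,R)\supset\bar\Omega$. For small $t>0$ let $f_t$ be a continuous function supported in $\{d\leq3t\}$, with $0\leq f_t\leq\max\psi$ and $f_t=\max\psi$ on $\{d\leq2t\}$. Let $g_t$ solve the Monge-Amp\`ere equation with density $f_t$ and zero boundary value on $B(0,R)$. The $L^2$ estimate of Cheng-Yau (see \cite{CeP}) gives
\[0\leq-g_t\leq C\|f_t\|_{L^2}^{1/n}\leq Ct^{1/(2n)}.\]
Put
\[\underline u=\varphi+g_t+\max\big\{(\max\psi)^{1/n}(|z|^2-R^2),\ C't^{-\gamma}\lambda\big\}.\]
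For large $C'$ the maximum equals its first entry on $\{d>t\}$. So the Monge-Amp\`ere measure of $\underline u$ is at least that of $u$, and $\underline u\leq u$ by the comparison principle. At a point near $\partial\Omega$ take $t=\sqrt d$. This gives $u\geq\varphi-Cd^\beta$ for some $\beta\in(0,1)$. As $u$ lies below the harmonic extension of $\varphi$, we get $|u-\varphi|\leq Cd^\beta$.

For small $\xi\in\mathbb{C}^n$, the comparison principle on $\Omega\cap(\Omega-\xi)$ now gives
\[u(z+\xi)+C|\xi|(|z|^2-R^2)-C|\xi|^\beta\leq u(z).\]
Thus $u$ is H\"older continuous.

If $\varphi=0$, then $u<0$ in $\Omega$. We apply Theorem \ref{thm-main} with $w=\delta(|z|^2-R^2)$ and let $\delta\downarrow0$. In the second case we apply Theorem \ref{thm-manifold}. \qed

\subsection{Proof of Theorem \ref{thm-big}}
Let $D$ be the ample locus. By \cite{BEGZ} and \cite[Theorem D]{DDGHKZ}, the potential $u$ is a locally H\"older continuous solution of \eqref{mainequ} on $D$. By \cite[Theorem 3.17]{Bou} there is a strictly $\chi$-PSH function $w_0$ on $M$ with analytic singularities and $\{w_0=-\infty\}=M\setminus D$.

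For small $\epsilon>0$ the function $w=(1+\epsilon)w_0$ is still strictly $\chi$-PSH. Since $u$ has minimal singularities, $u\geq w_0-C$. Hence $w-u\leq\epsilon w_0+C$. So the sets $D\cap\{u<w+j\}$, $j=1,2,\dots$, are relatively compact in $D$ and exhaust it. Theorem \ref{thm-main} completes the proof. \qed

\section{Proof of Theorem \ref{thm-sharp}}\label{sec7}

It remains to construct the examples. We use the classical partial Legendre transform, which turns harmonic functions on $\mathbb{R}^3$ into solutions on $\mathbb{C}^2$; this is a form of the Gibbons-Hawking ansatz. For other solutions with poor continuity we refer to Wang-Wang \cite{WW}. The feature needed here is a singular set which ends in the interior.

\subsection{A solution which is singular along a half-plane}
Assume \eqref{osgood} fails, and define a probability measure on $(0,1)$ by
\[\nu=\sum_{k\geq1}\Big(\frac1{\Lambda(k)}-\frac1{\Lambda(k+1)}\Big)\delta_{e^{-k}}.\]
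Then $\nu((0,e^{-k}])=1/\Lambda(k)$ and $\int\log(1/s)\,d\nu=\sum_k1/\Lambda(k)<\infty$.

Write $x=\mathrm{Re}\,z_1$ and $\rho=|z_2|$. For $\mu\in\mathbb{R}$ and $\rho>0$, with the abbreviations $a=\mu-s$ and $R=\sqrt{a^2+\rho^2}$, set
\[H(\mu,\rho)=\frac{\mu^2}2-\frac{\rho^2}4-\int\big(a\log(R-a)+R\big)\,d\nu(s).\]
Direct computation gives
\begin{equation}\label{H}
\begin{gathered}
H_\mu=\mu-\int\log(R-a)\,d\nu,\qquad H_{\mu\mu}=1+\int\frac{d\nu}R,\\
H_\rho=-\frac\rho2-\int\frac{R+a}\rho\,d\nu,
\end{gathered}
\end{equation}
and so $H_{\rho\rho}+H_\rho/\rho=-H_{\mu\mu}$. The function
\[u(z_1,z_2)=\max_\mu\,\{\mu x-H(\mu,\rho)\}\]
is smooth for $z_2\neq0$, where $u_{1\bar1}=1/(4H_{\mu\mu})>0$ and
\[\det(u_{i\bar j})=-\frac{H_{\rho\rho}+H_\rho/\rho}{16H_{\mu\mu}}=\frac1{16}.\]

For $\mu\leq0$, the function $H+\rho^2/4$ increases as $\rho\downarrow0$ to
\[H_0(\mu)=\frac{\mu^2}2+\int(s-\mu)\big(\log(2(s-\mu))-1\big)\,d\nu.\]
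On $\{z_2=0\}$ we define $u$ to be $u_0(x)=\max_{\mu\leq0}\{\mu x-H_0(\mu)\}$. Then
\begin{equation}\label{lower}
u\geq u_0+\rho^2/4.
\end{equation}
The number $x_0=H_0'(0^-)=-\int\log(2s)\,d\nu$ is finite. Hence $u_0(x)=u_0(x_0)$ for $x\geq x_0$, and $u_0(x)>u_0(x_0)$ for $x<x_0$.

\begin{lemma}
The function $u$ is $\Lambda$-continuous on $\mathbb{C}^2$.
\end{lemma}

\begin{proof}
We work on a bounded set. Since $u$ increases in $\rho$, it is locally bounded. It is convex in $x$, so the maximizer $\mu=u_x$ is bounded. By \eqref{H}, $|u_\rho|=|H_\rho|\leq C/\rho$.

Let $\rho\leq\frac12$. For $a\leq0$ we have $R+a\leq\rho$. Hence $H\geq H_0-C\rho$ on $\{\mu\leq0\}$. For bounded $\mu>0$ we have $H_\mu\geq-C$, and so $H\geq H_0(0)-C\rho-C\mu$. In both cases
\[0\leq u-u_0\leq C(\rho+\mu_+).\]
For $a\geq0$ we have $R-a\leq\rho$. So if the maximizer satisfies $\mu\geq e^{-k}$, then
\[x=H_\mu\geq\frac{\log(1/\rho)}{\Lambda(k)}-C.\]
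It follows that $0\leq u-u_0\leq Ce^{-k}$ for $\rho\leq2\delta_k$, where $\delta_k=e^{-C\Lambda(k)}$.

If two points are at distance at most $\delta_k^2$, then either both satisfy $\rho\leq2\delta_k$ or both satisfy $\rho\geq\delta_k$. In either case the values of $u$ differ by at most $Ce^{-k}$. This is \eqref{modulus}.
\end{proof}

Being continuous, $u$ is plurisubharmonic across $\{z_2=0\}$, and its Monge-Amp\`ere measure puts no mass there. So $\det(u_{i\bar j})=\frac1{16}$ on $\mathbb{C}^2$ in the weak sense. Since $u$ is constant on the half-plane $\{x\geq x_0,\ z_2=0\}$, it is not $C^2$ near any point of this half-plane.

\subsection{Completion of the proof}
Let $\zeta=z_1-x_0$ and $\epsilon=u_0(x_0-1)-u_0(x_0)>0$. On $\mathbb{C}^n$ put
\[v=4\big(u(z_1,z_2)-u_0(x_0)\big)+\sum_{j\geq3}|z_j|^2+\epsilon\,\mathrm{Re}(2\zeta-\zeta^2)-\epsilon.\]
Then $\det(v_{i\bar j})=1$, and $v=-\epsilon$ at the singular point $(x_0,0,\dots,0)$. By \eqref{lower}, $v\geq0$ where $\mathrm{Re}\,\zeta=\pm1$, and
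\[v\geq\epsilon(\mathrm{Im}\,\zeta)^2+\sum_{j\geq2}|z_j|^2-4\epsilon\quad\mbox{where }|\mathrm{Re}\,\zeta|\leq1.\]
So the component $\Omega$ of $\{v<0\}$ containing that point is bounded. It is hyperconvex, because $v$ is a negative plurisubharmonic exhaustion. The solution of \eqref{dirichlet} on $\Omega$ with $\psi=1$ is $v$, which is $\Lambda$-continuous and not in $C^2(\Omega)$. \qed

\subsection{Further discussion}
For general boundary values, Theorem \ref{thm-main} identifies the singular set.

\begin{corollary}
Let $\bar M$ be compact with boundary, and suppose it carries an admissible function $w_0\in C^\infty(\bar M)$. Let $u\in C(\bar M)$ be a locally H\"older continuous solution of \eqref{mainequ}-\eqref{bdy}. Let $\check u$ be the pointwise supremum of all quasi-plurisubharmonic $w$ with $\fg[w]\geq0$ and $\limsup w\leq\varphi$ at $\partial M$. Then $\Sigma$ is the set of interior points at which $u=\check u$.
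\end{corollary}

\begin{proof}
Near a point outside $\Sigma$ we have $\fg[u]>0$. Adding a small bump function to $u$ shows that $u<\check u$ there. Conversely, let $u(z)<w(z)$ for some $w$ in the supremum. We may assume $w_0\leq u-1$. Then Theorem \ref{thm-main}, applied to $(1-\epsilon)w+\epsilon w_0$ with small $\epsilon$, gives $z\notin\Sigma$.
\end{proof}

We do not know whether this contact set is empty for arbitrary smooth boundary values on a smooth pseudoconvex domain of finite type. Also, Lemma \ref{lem-key} uses the behavior of the determinant under non-unitary linear maps. So the proof does not cover the other equations treated in \cite{Yuan}.

\appendix

\section{Key lemmas}\label{appendix}

Both lemmas are known. We state them with the dependence of constants used in Section \ref{sec4}. Here $B_r=B(0,r)$.

\subsection{The estimates of Bedford-Taylor and Calabi}

\begin{lemma}\label{lem-BT}
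Let $h\in C^\infty(\bar B_1)$ be plurisubharmonic with $\det(h_{i\bar j})=\psi_0$, a positive constant. Suppose the $C^2$ norm of $h|_{\partial B_1}$ is at most $P$, where $P\geq1$. Then
\[\sup_{B_{1/2}}|D^2h|\leq CP,\qquad[D^2h]_{C^{1/2}(B_{1/8})}\leq CP^{n+1},\]
where $C$ depends only on $n$ and on positive upper and lower bounds for $\psi_0$.
\end{lemma}

\begin{proof}
The first bound is the interior estimate of \cite[Theorem 6.7]{BT}, applied to $h/P$. That estimate needs no positive lower bound on the right-hand side.

Thus on $B_{1/2}$ the eigenvalues of $(h_{i\bar j})$ lie between $\lambda=C^{-1}P^{1-n}$ and $CP$. Consider the Ricci-flat K\"ahler metric $h_{i\bar j}$, with $L=h^{i\bar j}\partial_i\partial_{\bar j}$, Christoffel symbols $\Gamma$, and $S=|\Gamma|^2$. Calabi's identity \cite{Yau,PSS} and the twice differentiated equation give
\[LS=|\nabla\Gamma|^2+|\overline\nabla\Gamma|^2,\qquad L\big(\textstyle\sum_kh_{k\bar k}\big)\geq\lambda S.\]
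Let $\theta$ be a cutoff function supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. By the Cauchy-Schwarz inequality, $L(\theta^2S)\geq-C\lambda^{-1}S$. The maximum principle for $\theta^2S+C\lambda^{-2}\sum_kh_{k\bar k}$ gives $S\leq CP^{2n-1}$ on $B_{1/4}$. Hence $|\nabla\Delta h|\leq CP^{n+1}$ there, and the Schauder estimate for $\Delta$ finishes the proof.
\end{proof}

\subsection{Small perturbations}

\begin{lemma}[Savin \cite{Savin}]\label{lem-Savin}
There are $\epsilon_n,C_n>0$ such that every solution of $\det(\chi+u_{i\bar j})=\psi$ in $B_1$, with $\chi$ and $\psi$ smooth and
\[\sup_{B_1}\big|u-|x|^2\big|+|\chi|_{C^3(\bar B_1)}+|\psi-1|_{C^3(\bar B_1)}\leq\epsilon_n,\]
is smooth in $B_{1/2}$ and satisfies $|D^2u|\leq C_n$ there.
\end{lemma}

\begin{proof}
By the implicit function theorem the equation has a solution $u_*$ with $|u_*-|x|^2|_{C^{4,1/2}(\bar B_1)}\leq C\epsilon_n$. Then $v=u-u_*$ is a viscosity solution of
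\[F(D^2v,x):=\det{}_+\big(\fg[u_*]+v_{i\bar j}\big)-\psi=0.\]
The operator $F$ is degenerate elliptic, and $F(0,x)=0$. Near the zero matrix it is uniformly elliptic and uniformly $C^2$. By \cite[Theorem 1.1]{Savin}, a solution of such an equation with sufficiently small supremum norm is bounded in $C^{2,1/2}(B_{1/2})$. Smoothness follows from Schauder theory.
\end{proof}

\end{document}
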